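\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cat}{{\sf cat}}
\newcommand{\tc}{{\sf TC}}
\newcommand{\rH}{\widetilde H}
\DeclareMathOperator{\conn}{conn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Complexity and connectivity of random complexes]{Topological complexity and connectivity of medial regime random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random simplicial complex in the medial regime has topological complexity exactly $2$, a.a.s., with no homogeneity assumption and no restriction on the number of vertices. This answers both questions posed by Barmak and Farber. We also determine the connectivity of the complex up to an additive constant, and up to two consecutive values in the homogeneous case. The main tool for connectivity is a vanishing theorem for the integral homology of lower random complexes. It also proves Kahle's bouquet-of-spheres conjecture for random clique complexes with $p=n^{-\alpha}$.
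\end{abstract}

\maketitle

\section{Introduction}

In the lower multi-parameter model \cite{CF}, \cite{FMN}, each non-empty subset $\sigma$ of $[n]=\{1,\dots,n\}$ is selected independently with probability $p_\sigma$, and $X$ is the largest simplicial complex made of selected sets. The \emph{medial regime} \cite{FM} is the case $0<p\le p_\sigma\le P<1$, with $p$ and $P$ independent of $n$. When $p=P$ one speaks of a homogeneous medial regime (HMR) random complex.

Our first subject is the topological complexity $\tc(X)$, the invariant of \cite{Far0} which counts the continuous rules needed for motion planning in $X$. For $p_\sigma=1/2$, Farber \cite[\S 8]{Far} proved that $\tc(X)\le4$ asymptotically almost surely (a.a.s.), and he suggested that the true value is $2$. Barmak and Farber \cite[Theorems 16 and 19]{BF} proved that $\tc(X)\le 2$ throughout the medial regime, and that $\tc(X)=2$ for HMR complexes when $n$ runs through a certain set of density one. They asked \cite[\S 10]{BF} whether the homogeneity assumption and the restriction on $n$ can be removed.

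We remove both. Theorem \ref{thm:tc} states that \emph{every random complex in the medial regime satisfies $\tc(X)=2$, a.a.s., and more generally $\tc_s(X)=s$ for all $s\ge2$.} Here $\tc_s$ is the sequential topological complexity.

Our second subject is the connectivity of $X$, on which the upper bounds for $\tc(X)$ rest. Barmak \cite{Bar} showed that it tends to infinity. The best lower bound so far is $\log_3\ln n-O(1)\approx0.63\log_2\ln n$, see \cite[Corollary 10]{BF}. On the other hand, if $p_\sigma$ depends only on $\dim\sigma$, then the reduced Betti numbers vanish up to dimension $\log_2\ln n-O(1)$, see \cite{FM}. Whether there is torsion in between was asked in \cite[Remark 7.3]{Far}.

Theorem \ref{thm:conn} states that \emph{the connectivity of a random complex in the medial regime is $\log_2\ln n+O(1)$, a.a.s.} For an HMR complex the connectivity is $\lfloor\log_2\log_{1/p}n\rfloor-1$, unless $\log_2\log_{1/p}n$ is very close to an integer. It follows that $X$ is a $k$-fold suspension with $k=(1-o(1))\log_2\ln n$. The constant $1$ is optimal, and replaces the constant $0.26$ of \cite[Theorem 14]{BF}.

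These results come from two independent arguments. The first (Theorem \ref{thm:retract}) shows that suitable iterated suspensions of any fixed finite complex are retracts of $X$. It gives the lower bound for $\tc_s(X)$ without any comparison of face numbers. It also shows that $X$ has torsion in its homology, so that it is not a wedge of spheres. Suspensions of small complexes were used earlier by Kogan \cite{Kog} to find non-trivial Steenrod operations in a sparse regime.

The second argument (Theorem \ref{thm:van}) applies to the lower model in general. It shows that the integral homology vanishes up to dimension $d$ once the expected number of $(d+1)$-simplexes containing a given $d$-simplex is moderately large. The connectivity proofs of \cite{K1} and \cite{BF} cover $X$ by stars of vertices, and they lose because the intersection of two stars is much sparser than one link. We instead pass from $X$ to complexes resembling links through a sequence of random covers, in steps of decreasing size. The intersections which matter are then hardly sparser than a link. This shows that a new vertex kills, on average, a definite fraction of the homology. Killing homology gradually, with an a priori bound on torsion, is an idea used by Hoffman, Kahle and Paquette \cite{HKP} for the Linial--Meshulam model.

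Applied to clique complexes, Theorem \ref{thm:van} gives Theorem \ref{thm:bouquet}: \emph{for $k\ge3$ and $1/(k+1)<\alpha<1/k$, the clique complex of $G(n,n^{-\alpha})$ is homotopy equivalent to a wedge of $k$-spheres, a.a.s.} This was conjectured by Kahle, who proved the rational version \cite{K2}. We do not obtain a sharp threshold for the vanishing of integral homology; see \S\ref{sec:open}.

\section{Random simplicial complexes}\label{sec:model}

\subsection{The lower model}
Let $\Delta_n$ be the simplex with vertex set $[n]$, and let $p_\sigma\in[0,1]$ be given for each simplex $\sigma\in\Delta_n$. Take independent random variables $U_\sigma$, uniform on $(0,1)$. The \emph{lower random complex} with parameters $p_\sigma$ is
$$X=\{\sigma\in\Delta_n;\ U_\tau\le p_\tau \mbox{ for all non-empty }\tau\subseteq\sigma\}.$$
Thus $\PP(L\subseteq X)=\prod_{\sigma\in L}p_\sigma$ for every subcomplex $L$, as in \cite{FMN}. The parameters may depend on $n$.

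Two facts follow directly from the definition. The induced subcomplex $X_i=X\cap\Delta_i$ is a lower random complex with the same parameters. An intersection of independent lower random complexes is a lower random complex, whose parameters are the products of the corresponding parameters.

\subsection{The medial regime}
In the medial regime $p\le p_\sigma\le P$, where $0<p\le P<1$ are constants. We shall write $q=1/p$ and
\begin{equation}\label{eq:lambda}
\lambda=\log_2\log_{1/p}n,\qquad \Lambda=\log_2\log_{1/P}n,\qquad \eta=\frac{(\ln\ln n)^3}{\ln n}.
\end{equation}
Both $\lambda$ and $\Lambda$ equal $\log_2\ln n+O(1)$, the difference $\Lambda-\lambda\ge0$ does not depend on $n$, and $\eta\to0$. For large $n$ we have
\begin{equation}\label{eq:eta}
2^{\eta}\ge1+\eta/2,\qquad 2^{-\eta}\le1-\eta/2 .
\end{equation}

\section{Iterated suspensions as retracts}\label{sec:retract}

As usual, a space is $(-1)$-connected if it is non-empty.

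\begin{lemma}\label{lm:retract}
Let $J$ be a $(j-1)$-connected subcomplex of a finite simplicial complex $X$, where $j\ge1$. Suppose that no $j$-simplex of $J$ is a face of a simplex of $X$ not belonging to $J$. Then $J$ is a retract of $X$.
\end{lemma}

\begin{proof}
Let $X'$ be the subcomplex generated by the simplexes of $X$ not belonging to $J$. Then $X=J\cup X'$ and $\dim(J\cap X')<j$. Hence the inclusion $J\cap X'\to J$ is null-homotopic. By the homotopy extension property it extends to a map $X'\to J$. Together with the identity of $J$ this gives a retraction.
\end{proof}

\begin{theorem}\label{thm:retract}
Fix $t\ge0$ and a $(t-1)$-connected finite simplicial complex $K$ with $\kappa$ vertices. A random complex $X\subseteq\Delta_n$ in the medial regime has the following property, a.a.s. For every integer $m$ with
\begin{equation}\label{eq:range}
\Lambda+\eta-1-t\ \le\ m\ \le\ \lambda+\log_2\lambda-\kappa-2,
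\end{equation}
$X$ has a retract homeomorphic to the iterated suspension $\Sigma^mK$.
\end{theorem}

The length of the interval (\ref{eq:range}) is $\log_2\lambda-O(1)$, which tends to infinity.

\begin{proof}
It suffices to show that for each $m$ the probability of failure is $O(1/\ln n)$, uniformly in $m$. We assume that $n$ is large; in particular $m\ge1$.

Let $J$ be the join of $K$ with the boundary of an $m$-simplex, so that $J\cong\Sigma^mK$. The complex $J$ is $(j-1)$-connected, where $j=m+t$. It has
$$\nu=\kappa+m+1\le\lambda+\log_2\lambda-1$$
vertices. Its minimal non-faces are those of $K$ and the vertex set of the $m$-simplex, so their number $g$ does not depend on $m$.

For an injective map $f$ from the vertex set of $J$ to $[n]$, let $E_f$ be the event that
$$U_{f(\sigma)}\le p\ \mbox{ for all simplexes $\sigma$ of $J$},\qquad U_{f(\sigma)}>P\ \mbox{ for all minimal non-faces $\sigma$ of $J$}.$$
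If $E_f$ occurs, then $f(J)$ is an induced subcomplex of $X$. The probability $\pi$ of $E_f$ depends neither on $f$ nor on the individual parameters $p_\sigma$. Let $N$ be the number of maps $f$ for which $E_f$ occurs.

If the images of $f$ and $f'$ are disjoint, then $E_f$ and $E_{f'}$ are independent. If they have exactly $i\ge1$ common vertices, then the two events involve at most $2^i$ common variables, and so
$$\PP(E_f\cap E_{f'})\le\pi^2\,q^{2^i}(1-P)^{-g}.$$
The proportion of such pairs $(f,f')$ is at most $\binom\nu i(\nu/n)^i\le(\nu^2/n)^i$. The function $2^x/x$ increases for $x\ge2$ and has equal values at $1$ and $2$. Evaluating it at $\lambda+\log_2\lambda-1\ge\lambda$ gives $2^i/i\le2^\lambda/2$ for $1\le i\le\nu$, that is, $q^{2^i}\le n^{i/2}$. Therefore
$$\frac{\Var(N)}{(\E N)^2}\le(1-P)^{-g}\sum_{i=1}^\nu\left(\frac{\nu^2}{\sqrt n}\right)^i=O\left(\frac{\nu^2}{\sqrt n}\right).$$
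By the Chebyshev inequality, $N>\E N/2$ with probability $1-O(1/\ln n)$.

Call $f$ \emph{bad} if $E_f$ occurs and $\rho\cup\{x\}\in X$ for some $j$-simplex $\rho\in f(J)$ and some $x$ outside the image of $f$. The condition $\rho\cup\{x\}\in X$ forces $U_{\tau\cup\{x\}}\le P$ for all $2^{j+1}$ subsets $\tau\subseteq\rho$, and these variables are independent of $E_f$. Since $j+1\ge\Lambda+\eta$, inequality (\ref{eq:eta}) gives
$$\PP(f\mbox{ is bad}\mid E_f)\le2^\nu\, n\,P^{2^{j+1}}\le2^\nu n^{1-2^\eta}\le\lambda2^\lambda e^{-(\ln\ln n)^3/2}=O(1/\ln n).$$
By the Markov inequality, fewer than $\E N/2$ maps are bad, with probability $1-O(1/\ln n)$.

So, with probability $1-O(1/\ln n)$, there is a map $f$ which is not bad and for which $E_f$ occurs. As $f(J)$ is induced, every simplex of $X$ not in $f(J)$ has a vertex outside the image of $f$. Hence Lemma \ref{lm:retract} applies to $f(J)$.
\end{proof}

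\begin{corollary}\label{cor:torsion}
Let $\Gamma$ be a fixed non-trivial finite abelian group. For a random complex $X$ in the medial regime, $\Gamma$ is a direct summand of $H_{\lceil\Lambda\rceil+1}(X;\Z)$, a.a.s. In particular, $X$ is not homotopy equivalent to a wedge of spheres, a.a.s.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:retract} with $t=0$ and $m=\lceil\Lambda\rceil$ to a finite complex $K$ with $H_1(K;\Z)=\Gamma$.
\end{proof}

\section{Topological complexity in the medial regime}\label{sec:tc}

Let $X$ be a connected finite complex and let $s\ge2$. The \emph{sequential topological complexity} $\tc_s(X)$, see \cite{Rud}, is the least $k$ such that $X^s$ is covered by $k+1$ open sets, on each of which the $s$ projections $X^s\to X$ are all homotopic. One has $\tc_2=\tc$. We use the reduced versions of $\tc_s$ and of the Lusternik--Schnirelmann category $\cat$, which vanish on contractible spaces.

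We need two standard facts, see \cite{Rud}, \cite{BGRT}. Firstly,
\begin{equation}\label{eq:tccat}
\tc_s(X)\le\cat(X^s)\le s\cdot\cat(X).
\end{equation}
Secondly, $\tc_s(X)\ge k$ if there are $k$ classes in $H^*(X^s;\Q)$ which restrict to zero on the diagonal and have a non-zero product.

\begin{theorem}\label{thm:tc}
Let $X\subseteq\Delta_n$ be a random simplicial complex in the medial regime, with arbitrary parameters $p\le p_\sigma\le P$. With probability tending to $1$ as $n\to\infty$,
$$\cat(X)=1\qquad\mbox{and}\qquad\tc_s(X)=s\quad\mbox{for all }s\ge2.$$
In particular, $\tc(X)=2$, a.a.s.
\end{theorem}

\begin{proof}
By \cite[Corollary 10 and Theorem 15]{BF}, $X$ is connected and $\cat(X)\le1$, a.a.s. (This also follows from Theorem \ref{thm:susp} below.) By (\ref{eq:tccat}) it remains to prove that $\tc_s(X)\ge s$ for all $s$, a.a.s.

Let $m$ be whichever of $\lceil\Lambda\rceil$ and $\lceil\Lambda\rceil+1$ is even. For large $n$ it satisfies (\ref{eq:range}) with $K=S^0$ and $t=0$. Hence $S^m$ is a retract of $X$, a.a.s., and there is a non-zero class $u\in H^m(X;\Q)$. Let $u_i\in H^m(X^s;\Q)$ be its pull-back under the $i$-th projection. The classes $u_i$ commute, since $m$ is even. The product
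$$(u_1-u_2)^2(u_1-u_3)\cdots(u_1-u_s)$$
has $s$ factors, and each of them vanishes on the diagonal. Its K\"unneth component in $H^m(X;\Q)^{\otimes s}$ is $2(-1)^{s-1}\,u\otimes\dots\otimes u\ne0$. Thus $\tc_s(X)\ge s$.
\end{proof}

\section{Covers and the size of homology}\label{sec:covers}

From now on homology has integer coefficients, unless stated otherwise. It is computed from the augmented chain complex $\widetilde C_*$, so $\rH_{-1}(Y)=0$ if and only if $Y\ne\emptyset$.

\begin{definition}
For $d\ge-1$, a complex $Y$ is \emph{$d$-acyclic} if $\rH_j(Y)=0$ for all $-1\le j\le d$.
\end{definition}

The next lemma is a form of the homological nerve theorem, compare \cite{Mes}. Its point is that nothing is assumed about the homology of the individual members of the cover.

\begin{lemma}\label{lm:cover}
Let $d\ge0$ and let $Y_1,\dots,Y_B$ be subcomplexes of a finite complex $Y$, where $B\ge1$. Suppose that:
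\begin{enumerate}
\item[(a)] every $d$-simplex of $Y$ belongs to some $Y_b$;
\item[(b)] for each $I\subseteq[B]$ with $2\le|I|\le d+2$, the complex $Y_I=\bigcap_{b\in I}Y_b$ is $(d+1-|I|)$-acyclic.
\end{enumerate}
Then $\rH_d(Y)$ is generated by the images of the groups $\rH_d(Y_b)$.
\end{lemma}

\begin{proof}
Let $Y'=\bigcup_bY_b$. By (a), the map $\rH_d(Y')\to\rH_d(Y)$ is onto. Consider the Mayer--Vietoris double complex with terms $\bigoplus_{|I|=i+1}\widetilde C_j(Y_I)$, where $i\ge0$ and $j\ge-1$. For each simplex of $Y'$, including the empty one, the sets $I$ for which it belongs to $Y_I$ form a full simplex. So the $j$-th row is a resolution of $\widetilde C_j(Y')$, and there is a spectral sequence
$$E^1_{i,j}=\bigoplus_{|I|=i+1}\rH_j(Y_I)\ \Longrightarrow\ \rH_{i+j}(Y').$$
By (b), $E^1_{i,d-i}=0$ for all $i\ge1$. Hence the edge map $E^1_{0,d}\to\rH_d(Y')$ is onto.
\end{proof}

We shall measure a finitely generated abelian group $H$ in two ways:
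\begin{equation}\label{eq:mu}
\mu(H)=\rank H\qquad\mbox{or}\qquad\mu(H)=\log_2|H|\in[0,\infty].
\end{equation}
Both functions are additive on short exact sequences. In particular, if $H$ is generated by subgroups $A_1,\dots,A_M$, then $\mu(H)\le\sum_b\mu(A_b)$. Besides, $\mu(H)\ne0$ implies $\mu(H)\ge1$. The following bound is well known, compare \cite{Kal}, \cite{HKP}.

\begin{lemma}\label{lm:size}
Let $Y\subseteq\Delta_n$ and $0\le d\le n-2$, and let $\mu$ be either function in (\ref{eq:mu}). If $\mu(\rH_d(Y))$ is finite, then it is at most $n^{d+2}$.
\end{lemma}

\begin{proof}
The complex $Y$ has at most $n^{d+1}$ simplexes of dimension $d$, which bounds the rank. If $\rH_d(Y)$ is finite, then it embeds in the torsion subgroup of the cokernel of $\partial:C_{d+1}(Y)\to C_d(Y)$. The order of this subgroup divides every $r\times r$ minor of $\partial$, where $r=\rank\partial\le n^{d+1}$. Each column of $\partial$ has $d+2$ non-zero entries, all equal to $\pm1$. By the Hadamard inequality the order is at most $(d+2)^{r/2}\le2^{n^{d+2}}$.
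\end{proof}

\section{Vanishing of integral homology}\label{sec:van}

\subsection{Weights}
A \emph{weight} is a sequence $w=(w_1,w_2,\dots)$ of non-negative real numbers. Weights are compared termwise. We denote by $S$ the shift, $(Sw)_j=w_{j+1}$.

\begin{definition}
A lower random complex is \emph{$w$-dense} if $p_\sigma\ge e^{-w_{|\sigma|}}$ for all $\sigma$, where $|\sigma|$ is the number of vertices of $\sigma$. It has \emph{type $w$} if equality holds for all $\sigma$.
\end{definition}

The intersection of independent $w$-dense and $w'$-dense complexes is $(w+w')$-dense, and similarly for types. For $d\ge-1$ set
$$\psi_d(w)=\sum_{j=0}^{d+1}\binom{d+1}{j}w_{j+1}.$$
In a complex of type $w$, the number $e^{-\psi_d(w)}$ is the conditional probability that a given $d$-simplex of the complex extends by a given new vertex. The function $\psi_d(w)$ is linear in $w$ and non-decreasing in both $w$ and $d$. The Pascal rule gives
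\begin{equation}\label{eq:pascal}
\psi_{d-1}\big((1+S)w\big)=\psi_d(w),\qquad d\ge0.
\end{equation}

\begin{theorem}\label{thm:van}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $0\le d\le(\ln n)^2$, and let $w$ be a weight such that
$$n\,e^{-\psi_d(w)}\ \ge\ e^{30(\ln\ln n)^2}.$$
Then any $w$-dense lower random complex $X\subseteq\Delta_n$ is $d$-acyclic with probability at least $1-e^{-(\ln n)^5}$.
\end{theorem}

\subsection{The inductive statement}
Fix integers $n,h\ge1$ and real numbers $R\ge2$ and $\Phi\ge0$. Set
$$\theta=\frac1{1-2^{-h}},\qquad G=\left\lceil(2R)^{h+1}e^\Phi\right\rceil,\qquad\varepsilon_d=n^{(d+1)(d+7)}e^{-R}\quad(d\ge-1).$$

\begin{prop}\label{prop:ind}
Let $d\ge-1$, and suppose that
$$\theta^{d+1}\psi_d(w)\le\Phi\qquad\mbox{and}\qquad(2d+3)G\le N\le n.$$
Then a $w$-dense lower random complex $X\subseteq\Delta_N$ fails to be $d$-acyclic with probability at most $\varepsilon_d$.
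\end{prop}

\begin{proof}
We use induction on $d$, for all $w$ and $N$ simultaneously. If $d=-1$, then $w_1\le\Phi$, and $X$ is empty with probability at most $\exp(-Ge^{-\Phi})\le e^{-R}=\varepsilon_{-1}$.

Let $d\ge0$. By induction, $X$ is $(d-1)$-acyclic except with probability $\varepsilon_{d-1}$, so our task is to show that $\rH_d(X)=0$. Below $i$ is an integer with $N-2G\le i\le N$. Note that $i\ge(2d+1)G$, which is enough for the induction hypothesis to be used on $\Delta_i$ in all dimensions below $d$.

Write $X_i=X\cap\Delta_i$ and $H_i=\rH_d(X_i)$. For a subcomplex $Z\subseteq\Delta_i$, let $A_i(Z)\subseteq H_i$ be the image of $\rH_d(X_i\cap Z)$. Set
$$\Psi=\psi_d(w)-w_1=\sum_{j=1}^{d+1}\binom{d+1}{j}(Sw)_j.$$
A given $d$-simplex belongs to a complex of type $\alpha Sw$ with probability $e^{-\alpha\Psi}$.

\medskip
\emph{Step 1: a tree of random covers.} For $1\le j\le h$ let
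$$\alpha_j=\theta\,2^{-j},\qquad B_j=\left\lceil R\,e^{\alpha_j\Psi}\right\rceil.$$
Then $\alpha_1+\dots+\alpha_h=1$, and the product $M=B_1\cdots B_h$ satisfies
\begin{equation}\label{eq:M}
M\le(2R)^he^\Psi\le G\le n.
\end{equation}
Fix $i$. Consider the words $\omega=b_1\dots b_j$ with $0\le j\le h$ and $b_l\in[B_l]$. For each word $\omega$ of length $j\ge1$ take a random complex $T_\omega\subseteq\Delta_i$ of type $\alpha_jSw$. These complexes are taken independent of each other and of all the variables $U_\sigma$ defining $X$. Put
$$Z_\emptyset=\Delta_i,\qquad Z_{\omega b}=Z_\omega\cap T_{\omega b},\qquad Y_\omega=X_i\cap Z_\omega.$$
For each of the $M$ words $\omega$ of length $h$, the complex $Z_\omega$ has type $Sw$. We claim that
\begin{equation}\label{eq:gen}
H_i=\sum_{|\omega|=h}A_i(Z_\omega),\quad\mbox{except with probability at most }\ \delta=2n^{d+3}\varepsilon_{d-1}.
\end{equation}

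Let $\omega$ have length $j-1$, where $1\le j\le h$. We check the hypotheses of Lemma \ref{lm:cover} for the subcomplexes $Y_{\omega b}\subseteq Y_\omega$, $b\in[B_j]$. A given $d$-simplex lies in none of the complexes $T_{\omega b}$ with probability at most $\exp(-B_je^{-\alpha_j\Psi})\le e^{-R}$. So (a) fails with probability at most $n^{d+1}e^{-R}$.

Now let $2\le t\le d+2$. The intersection of the complexes $Y_{\omega b}$ over $t$ distinct values of $b$ is a $(w+\gamma Sw)$-dense lower random complex, where
$$\gamma=\alpha_1+\dots+\alpha_{j-1}+t\alpha_j=\theta\big(1+(t-2)2^{-j}\big)\le\theta(t-1).$$
Hence $w+\gamma Sw\le\theta(1+S)^{t-1}w$. Put $d'=d+1-t$, so that $-1\le d'\le d-1$. Applying (\ref{eq:pascal}) $t-1$ times, we obtain
$$\theta^{d'+1}\psi_{d'}(w+\gamma Sw)\le\theta^{d'+2}\psi_d(w)\le\theta^{d+1}\psi_d(w)\le\Phi.$$
By induction, the intersection is $d'$-acyclic except with probability $\varepsilon_{d'}\le\varepsilon_{d-1}$. There are at most $B_j^{d+2}\le n^{d+2}$ intersections to consider, so (b) fails with probability at most $n^{d+2}\varepsilon_{d-1}$.

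Since all $B_j\ge2$, there are at most $M\le n$ words of length less than $h$. Thus Lemma \ref{lm:cover} applies to all of them, except with probability at most
$$n\big(n^{d+1}e^{-R}+n^{d+2}\varepsilon_{d-1}\big)\le\delta.$$
Applying it successively, starting from $Y_\emptyset=X_i$, gives (\ref{eq:gen}).

\medskip
\emph{Step 2: adding a vertex.} Let $i<N$ and $v=i+1$. Define $W'_i\subseteq W_i\subseteq\Delta_i$ by
\begin{align*}
W_i&=\{\sigma\in\Delta_i;\ U_{\tau\cup\{v\}}\le p_{\tau\cup\{v\}}\mbox{ for all non-empty }\tau\subseteq\sigma\},\\
W'_i&=\{\sigma\in\Delta_i;\ U_{\tau\cup\{v\}}\le e^{-w_{|\tau|+1}}\mbox{ for all non-empty }\tau\subseteq\sigma\}.
\end{align*}
Let $\xi_i$ be the indicator of the event $U_{\{v\}}\le e^{-w_1}$. The complex $W'_i$ has type $Sw$. Moreover, $\xi_i$, $W'_i$ and the family $(U_\sigma)_{\sigma\subseteq[i]}$ are mutually independent.

The complex $L_i=X_i\cap W_i$ is $(1+S)w$-dense. By (\ref{eq:pascal}) and induction,
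\begin{equation}\label{eq:link}
\PP\big(L_i\mbox{ is not $(d-1)$-acyclic}\big)\le\varepsilon_{d-1}.
\end{equation}
If $v\notin X$, then $X_{i+1}=X_i$ and $\xi_i=0$. If $v\in X$, then $X_{i+1}=X_i\cup(v\ast L_i)$, and we have an exact sequence
$$\rH_d(L_i)\to H_i\to H_{i+1}\to\rH_{d-1}(L_i).$$
Therefore, whenever $L_i$ is $(d-1)$-acyclic,
\begin{equation}\label{eq:quot}
H_{i+1}\mbox{ is a quotient of }H_i,\mbox{ and it is a quotient of }H_i/A_i(W'_i)\mbox{ if }\xi_i=1.
\end{equation}

\medskip
\emph{Step 3: geometric decay.} Let $\mu$ be either function in (\ref{eq:mu}), and let $i_0$ be either $N-2G$ or $N-G$. For $i_0\le i\le i_0+G$, let $F_i$ be the event that $\mu(H_{i_0})<\infty$ and that $L_l$ is $(d-1)$-acyclic for all $i_0\le l<i$. This event is determined by $(U_\sigma)_{\sigma\subseteq[i]}$. On $F_i$ we have $\mu(H_i)\le D$, where $D=n^{d+2}$, by (\ref{eq:quot}) and Lemma \ref{lm:size}.

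Write $\E[\,\cdot\,;F]$ for the integral over an event $F$. Set $x_i=\E[\mu(H_i);F_i]$, and for $i<i_0+G$ set
$$y_i=\E\big[\mu(A_i(W'_i));F_i\big].$$
Each complex $Z_\omega$ with $|\omega|=h$ has the same distribution as $W'_i$, and both are independent of $(U_\sigma)_{\sigma\subseteq[i]}$. Hence $\E[\mu(A_i(Z_\omega));F_i]=y_i$, and (\ref{eq:gen}) gives
\begin{equation}\label{eq:xy1}
x_i\le My_i+D\delta.
\end{equation}
On $F_{i+1}$ we have, by (\ref{eq:quot}),
$$\mu(H_{i+1})\le\mu(H_i)-\xi_i\,\mu(A_i(W'_i)).$$
The right-hand side is non-negative on the larger event $F_i$. Using the independence of $\xi_i$, we get
\begin{equation}\label{eq:xy2}
x_{i+1}\le x_i-e^{-w_1}y_i.
\end{equation}
Let $\rho=e^{-w_1}/M\le1$. By (\ref{eq:M}) we have $\rho\ge(2R)^{-h}e^{-\Phi}$, and so $\rho G\ge R$. Inequalities (\ref{eq:xy1}) and (\ref{eq:xy2}) give
$$x_{i+1}-D\delta\le(1-\rho)(x_i-D\delta).$$
As $x_{i_0}\le D$, it follows that $x_{i_0+G}\le D(\delta+e^{-R})$. Since a non-zero value of $\mu$ is at least $1$,
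\begin{equation}\label{eq:decay}
\PP\big(F_{i_0+G}\mbox{ occurs and }\mu(H_{i_0+G})\ne0\big)\le D(\delta+e^{-R}).
\end{equation}

\medskip
\emph{Step 4: conclusion.} By (\ref{eq:link}), all the complexes $L_i$ with $N-2G\le i<N$ are $(d-1)$-acyclic, except with probability $2G\varepsilon_{d-1}\le n\varepsilon_{d-1}$. We use (\ref{eq:decay}) twice. With $\mu=\rank$ and $i_0=N-2G$, it shows that $H_{N-G}$ is finite. With $\mu=\log_2|\cdot|$ and $i_0=N-G$, it then shows that $H_N=0$. Altogether, $X$ fails to be $d$-acyclic with probability at most
$$(1+n)\varepsilon_{d-1}+2n^{d+2}\big(2n^{d+3}\varepsilon_{d-1}+e^{-R}\big)\le8n^{2d+5}\varepsilon_{d-1}\le n^{2d+7}\varepsilon_{d-1}=\varepsilon_d,$$
where we used $n\ge3G\ge3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:van}}
We apply Proposition \ref{prop:ind} with
$$N=n,\qquad R=(\ln n)^6,\qquad h=\lceil3\log_2\ln n\rceil+3,\qquad\Phi=\psi_d(w)+1.$$
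We have $(d+1)2^{-h}\le1/(4\ln n)$, and hence $\theta^{d+1}\le1+1/\ln n$. Since $\psi_d(w)\le\ln n$, this gives $\theta^{d+1}\psi_d(w)\le\Phi$. Next,
$$\ln\big((2d+3)G\big)\le\psi_d(w)+\left(\frac{18}{\ln2}+o(1)\right)(\ln\ln n)^2,$$
where the term $o(1)$ depends only on $n$. As $18/\ln2<30$, we have $(2d+3)G\le n$ for large $n$. Finally, $\varepsilon_d\le\exp\big(2(\ln n)^5-(\ln n)^6\big)\le e^{-(\ln n)^5}$ for large $n$. \qed

\section{Connectivity and iterated suspensions in the medial regime}\label{sec:conn}

Let $\conn X$ denote the largest $r$ such that $X$ is $r$-connected. We use the notation (\ref{eq:lambda}).

\begin{theorem}\label{thm:conn}
A random simplicial complex $X\subseteq\Delta_n$ in the medial regime satisfies
$$\lfloor\lambda-\eta\rfloor-1\ \le\ \conn X\ \le\ \lceil\Lambda+\eta\rceil-2,$$
a.a.s. The lower bound needs only the assumption $p_\sigma\ge p$.
\end{theorem}

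\begin{proof}
The complex $X$ is $w$-dense for the constant weight $w_j=\ln q$. For $d=\lfloor\lambda-\eta\rfloor-1$, inequality (\ref{eq:eta}) gives
$$\psi_d(w)=2^{d+1}\ln q\le2^{-\eta}\ln n\le\ln n-\tfrac12(\ln\ln n)^3.$$
By Theorem \ref{thm:van}, $X$ is $d$-acyclic, a.a.s. Under the assumption $p_\sigma\ge p$ it is also simply connected, a.a.s., by \cite[Corollary 10]{BF}; see also \cite[Theorem 3.1]{FM}. The Hurewicz theorem gives the lower bound.

For the upper bound, apply Theorem \ref{thm:retract} with $K=S^0$, $t=0$ and $m=\lceil\Lambda+\eta\rceil-1$. It shows that $S^m$ is a retract of $X$, so $X$ is not $m$-connected, a.a.s.
\end{proof}

For HMR complexes $\Lambda=\lambda$, and we obtain the following.

\begin{corollary}\label{cor:hmr}
Let $X\subseteq\Delta_n$ be an HMR random complex. The following holds a.a.s. If the distance from $\lambda$ to the nearest integer exceeds $\eta$, then
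$$\conn X=\lfloor\lambda\rfloor-1.$$
Otherwise $\conn X\in\{\ell-2,\ell-1\}$, where $\ell$ is the integer nearest to $\lambda$.
\end{corollary}

\begin{remark}
(1) In the first case of Corollary \ref{cor:hmr}, the first non-trivial homotopy group of $X$ lies in dimension $\lfloor\lambda\rfloor$. This is the critical dimension of \cite[\S 6]{BF}.

(2) Taking all $p_\sigma$ equal to $p$, or all equal to $P$, shows that both bounds in Theorem \ref{thm:conn} are attained.

(3) For any fixed $\delta_0>0$ we get $\rH_j(X)=0$ for $j\le\lambda-1-\delta_0$, a.a.s. This is the range in which \cite[Theorem 3.1]{FM} gives the vanishing of Betti numbers, when $p_\sigma$ depends only on $\dim\sigma$. So that assumption is unnecessary, as expected in \cite{FM}, and there is no torsion in this range.
\end{remark}

\begin{theorem}\label{thm:susp}
Let $X\subseteq\Delta_n$ be a random simplicial complex in the medial regime.
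\begin{enumerate}
\item[(a)] There is a constant $C=C(p,P)$ such that $X$ has the homotopy type of a $\lfloor\lambda-\log_2\lambda-C\rfloor$-fold suspension, a.a.s.
\item[(b)] For any constant $C'$, the complex $X$ does not have the homotopy type of a $\lfloor\lambda-C'\rfloor$-fold suspension, a.a.s.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $\nu=\lceil\Lambda+\log_2\Lambda\rceil+1$. The expected number of simplexes of $X$ with $\nu$ vertices is at most $n^\nu P^{2^\nu-1}\le P^{-1}n^{\nu-2\Lambda}$, which tends to $0$. So $\dim X\le\Lambda+\log_2\Lambda$, a.a.s., as is known from \cite{FM}. By Theorem \ref{thm:conn}, $X$ is $(c-1)$-connected with $c=\lfloor\lambda-\eta\rfloor$, a.a.s. Thus
$$2c-\dim X\ge\lambda-\log_2\lambda-O(1).$$
It remains to recall that a $(c-1)$-connected CW-complex $X$, with $c\ge2$ and $2c-\dim X\ge k\ge1$, has the homotopy type of a $k$-fold suspension \cite[Theorem 12]{BF}.

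(b) Fix an integer $t\ge2$ with $t>\Lambda-\lambda+C'+2$. Let $K$ be a finite simplicial complex homotopy equivalent to $\mathbb{RP}^{2t}/\mathbb{RP}^{t-1}$. It is $(t-1)$-connected, and $Sq^t$ is non-zero on $H^t(K;\Z/2)$. Theorem \ref{thm:retract} with $m=\lceil\Lambda\rceil-t$ shows that $Sq^t$ is non-zero on $H^{\lceil\Lambda\rceil}(X;\Z/2)$, a.a.s. If $X\simeq\Sigma^kY$, then $Sq^t$ is non-zero on $\widetilde H^{\lceil\Lambda\rceil-k}(Y;\Z/2)$. Since $Sq^t$ vanishes in degrees below $t$, we get $k\le\lceil\Lambda\rceil-t<\lambda-C'-1$.
\end{proof}

\section{Random clique complexes}\label{sec:clique}

Let $X(n,p)$ be the clique complex of the random graph $G(n,p)$, where $p$ may now depend on $n$. It is the lower random complex of type $w=(0,\ln(1/p),0,0,\dots)$, and $e^{-\psi_d(w)}=p^{d+1}$. Theorem \ref{thm:van} gives:

\begin{corollary}\label{cor:clique}
If $0\le d\le(\ln n)^2$ and $np^{d+1}\ge e^{30(\ln\ln n)^2}$, then $\rH_j(X(n,p);\Z)=0$ for all $j\le d$, a.a.s.
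\end{corollary}

For fixed $d$ the exponent $d+1$ is the correct one: Kahle \cite{K2} showed that rational homology in dimension $d$ disappears when $np^{d+1}$ is of order $\ln n$. Over $\Z$, the earlier result \cite{K1} has the exponent $2d+1$. For $d=1$ and coefficients $\Z/2$, the sharp threshold was found in \cite{DHK}.

The next theorem contains the bouquet-of-spheres conjecture in the form stated in \cite[\S 4]{Mal}, namely for $p=n^{-\alpha}$ with $1/(k+1)<\alpha<1/k$.

\begin{theorem}\label{thm:bouquet}
Fix $k\ge3$ and $\epsilon>0$. If
$$n^{-1/k}\,e^{30(\ln\ln n)^2/k}\ \le\ p\ \le\ n^{-1/(k+1)-\epsilon},$$
then $X(n,p)$ is homotopy equivalent to a wedge of $k$-dimensional spheres, a.a.s.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:clique}, the complex is $(k-1)$-acyclic, a.a.s. By \cite[Theorem 3.4]{K1}, it is simply connected, a.a.s., whenever $np^3/\ln n\to\infty$. This condition holds because $k\ge3$. Hence $X(n,p)$ is $(k-1)$-connected. Malen \cite[Theorem 1.1]{Mal} proved that for $p\le n^{-1/(k+1)-\epsilon}$ it collapses onto a complex of dimension at most $k$, a.a.s. A $(k-1)$-connected complex of dimension at most $k$ is homotopy equivalent to a wedge of $k$-spheres.
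\end{proof}

\begin{remark}
Suppose that all vertices are present and that $p_\sigma=n^{-\alpha_{\dim\sigma}}$ for $\dim\sigma\ge1$, with fixed $\alpha_i\ge0$. Fowler \cite{Fow} proved that the reduced rational cohomology vanishes in dimension $d$, a.a.s., if $\sum_{i=1}^{d+1}\binom{d+1}{i}\alpha_i<1$. Theorem \ref{thm:van} gives the vanishing of integral homology under the same condition.
\end{remark}

\section{Open questions}\label{sec:open}

Theorem \ref{thm:tc} settles the value of the topological complexity in the medial regime. Two finer questions remain.

1. Can the quantity $e^{30(\ln\ln n)^2}$ in Theorem \ref{thm:van} be replaced by $C(d+1)\ln n$, for a constant $C$? For the Linial--Meshulam model the sharp integral threshold is known \cite{NP}. Our proof loses a power of $\ln n$ at each of the $h$ levels of the tree of covers. A sharp threshold would locate the transition between the two values in Corollary \ref{cor:hmr} more precisely.

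2. What is the largest $k$ such that a random complex in the medial regime is a $k$-fold suspension? By Theorem \ref{thm:susp}, the difference $\lambda-k$ tends to infinity and is at most $\log_2\lambda+O(1)$.

\end{document}
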